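# A short proof of Ros's eigenvalue bound in genus three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of Ros's inequality $\lambda_1\cdot\mathrm{Area}\le16(4-\sqrt7)\pi$ for closed orientable surfaces of genus three. It uses three holomorphic 1-forms, a cross product, the Gauss–Bonnet formula, and the minimum of one function on $SL_3(\mathbb C)$. The argument extends to every genus $g$ and gives the asymptotically sharp bound $(\pi+o(1))g$.

## 1. Introduction

Let $\Lambda_1(g)$ be the supremum of $\lambda_1\cdot\mathrm{Area}$ over all Riemannian metrics on a closed connected orientable surface of genus $g$. Here $\lambda_1$ is the first positive eigenvalue of the Laplacian. Building on Hersch [H], Yang and Yau [YY] obtained a bound that gives $\Lambda_1(3)\le24\pi$. Ros improved it.

**Theorem 1** (Ros [R1]). $\ \Lambda_1(3)\le16(4-\sqrt7)\pi\approx21.668\,\pi$.

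To my knowledge this is still the best upper bound. It is close to sharp, since the Klein quartic gives $\Lambda_1(3)>21.424\,\pi$ [R3].

**Previous proofs.** The proofs I know are the original one and its generalizations by Karpukhin and Vinokurov [KV] and by Ros [R2]. All three rely on the ingredients in the middle column below.

| Task | [R1], [KV], [R2] | This paper |
|---|---|---|
| Find a curve | The canonical embedding, with Yang–Yau for the hyperelliptic case; or Brill–Noether theory | A basis of holomorphic 1-forms, with no case distinction |
| Bound the energy | Identities for the second fundamental form and the Laplacian of the mean curvature vector of a curve in $\mathbb{CP}^n\subset\{\text{Hermitian matrices}\}$ | The first derivative of a rank-one projection, and Pythagoras |
| Make the mean zero | The boundary extension and degree theorem of Bourguignon, Li and Yau [BLY], then a distance estimate and a homotopy | A proper function attains its minimum |

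**What is new.** Section 2 is a complete proof of Theorem 1 that uses nothing from the middle column. Beyond calculus and linear algebra, it needs only these textbook facts, which the earlier proofs also rest on:

* the Rayleigh principle;
* a closed oriented Riemannian surface of genus $g$ is a Riemann surface with $g$ linearly independent holomorphic 1-forms;
* the Gauss–Bonnet formula $\int K\,dA=2\pi(2-2g+\sum\beta_i)$ for a metric with cone angles $2\pi(1+\beta_i)$.

Section 3 is a by-product and is not needed for Theorem 1. It applies the same proof in every genus and deduces that $\Lambda_1(g)/g\to\pi$. The best previous estimate I know is $\limsup\Lambda_1(g)/g\le4(3-\sqrt5)\pi\approx3.056\,\pi$ [R2].

**Credit.** Testing with projection matrices comes from [BLY]. Up to a constant factor, the test map in Section 2 is Ros's, rewritten in terms of the canonical curve and its dual curve. Finding a balanced position by minimizing a logarithmic norm is the idea of Kempf and Ness [KN]. Biliotti and Ghigi [BG] developed it for measures, with eigenvalue bounds in view. The energy computations are forms of the classical Plücker and Frenet formulas [GH, Ch. 2, §4]. Everything we need from these sources is proved below.

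## 2. Proof of Theorem 1

Scale the metric on the surface $\Sigma$ so that its area measure $\mu$ has mass one. Let $z=x+iy$ denote a local holomorphic coordinate. Vectors are columns, and matrices carry the norm $|M|^2=\operatorname{tr}M^*M$.

A smooth map $X$ from $\Sigma$ to the Hermitian matrices has energy $E(X)=\int|dX|^2d\mu=\int4|X_z|^2\,dx\,dy$. The Rayleigh principle, applied to each entry, gives
$$\lambda_1\int|X|^2\,d\mu\le E(X)\qquad\text{whenever }\int X\,d\mu=0.\tag{1}$$

For a vector $f\ne0$, let $\Pi_f=ff^*/|f|^2$ be the orthogonal projection onto $\mathbb Cf$.

**Lemma.** *Let $f\,dz^k\not\equiv0$, with $k\ge1$, be a vector-valued holomorphic $k$-differential on a closed surface of genus $g$. Then $\Pi_f$ extends smoothly over the zeros of $f$, and $E(\Pi_f)\le8\pi k(g-1)$.*

*Proof.* Multiplying $f$ by a nonzero scalar does not change $\Pi_f$. So $\Pi_f$ is independent of the coordinate, and it extends over a zero of order $m$ as $\Pi_{f/z^m}$. Away from the zeros, differentiation gives
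$$(\Pi_f)_z=\frac{(I-\Pi_f)f'f^*}{|f|^2},\qquad |(\Pi_f)_z|^2=\frac{|f|^2|f'|^2-|f^*f'|^2}{|f|^4}=\partial_z\partial_{\bar z}\log|f|^2.\tag{2}$$
Hence $4|(\Pi_f)_z|^2dx\,dy=-2k\,K\,dA$, where $K\,dA$ is the curvature form of the metric $|f|^{2/k}|dz|^2$. The cone angles of this metric are $2\pi(1+m/k)\ge2\pi$, so $\int K\,dA\ge2\pi(2-2g)$. ∎

### Step 1. The test map

Let $g=3$. Write a basis of holomorphic 1-forms as a $\mathbb C^3$-valued form $u\,dz$, and put
$$v=u\times u',$$
using the complex bilinear cross product. A coordinate change $z=\varphi(\zeta)$ multiplies $u$ by $\varphi'$ and $v$ by $(\varphi')^3$. Thus $v\,dz^3$ is a holomorphic cubic differential. A change of basis $u\mapsto Au$ with $A\in SL_3(\mathbb C)$ replaces $v$ by $A^{-T}v$, where $A^{-T}$ is the inverse transpose.

The components of $v$, like those of $u$, are linearly independent. Indeed, every nonzero vector has the form $a\times b$ with $a,b$ independent, and
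$$(a\times b)^Tv=(a^Tu)(b^Tu)'-(b^Tu)(a^Tu)'\not\equiv0$$
because $b^Tu/a^Tu$ is not constant.

Fix $t>0$, and define
$$P=\Pi_u,\qquad Q=(\Pi_v)^T=\Pi_{\bar v},\qquad X=P-tQ-\tfrac{1-t}{3}I .$$
The map $X$ is smooth, Hermitian and traceless.

By (2), the columns of $P$ and $P_z$ lie in the span of $u$ and $u'$. By the transpose of (2), the columns of $Q$ and $Q_z$ are multiples of $\bar v$. But $\bar v$ is orthogonal to $u$ and $u'$, since $v^Tu=v^Tu'=0$. Hence $P\perp Q$ and $P_z\perp Q_z$. Pythagoras and the Lemma, with $k=1$ and $k=3$, give
$$\begin{aligned}|X|^2&=1+t^2-\tfrac13(1-t)^2=\tfrac23(1+t+t^2),\\ E(X)&=E(P)+t^2E(Q)\le16\pi(1+3t^2).\end{aligned}\tag{3}$$
This holds for every choice of basis.

### Step 2. Some basis gives $\int X\,d\mu=0$

For $f\in\{u,v\}$ and $A\in SL_3(\mathbb C)$, put
$$F_f(A)=\int\log\frac{|Af|}{|f|}\,d\mu .$$
The integrand equals $\frac12\log\operatorname{tr}(A\Pi_fA^*)$, so it is smooth on $SL_3(\mathbb C)\times\Sigma$.

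We claim that $F_f(A)\to\infty$ as $|A|\to\infty$. Let $|A_n|\to\infty$. Passing to a subsequence, we may assume that $A_n/|A_n|\to L\neq0$. The components of $f$ are independent, so $Lf$ has only finitely many zeros. At every other point,
$$\frac{\log(|A_nf|/|f|)}{\log|A_n|}\longrightarrow1 .$$
These quotients lie in $[-2,1]$, because the three singular values of $A_n$ are at most $|A_n|$ and have product one. By bounded convergence, $F_f(A_n)/\log|A_n|\to1$. This proves the claim.

In particular $F_v$ is bounded below. Therefore
$$F(A)=F_u(A)+tF_v(A^{-T})$$
tends to infinity with $|A|$, and so attains its minimum at some $A_0$. Replacing $u$ by $A_0u$ replaces $F(A)$ by $F(AA_0)-F(A_0)$, so we may assume $A_0=I$. Then, for every traceless Hermitian $H$,
$$0=\frac{d}{ds}\Big|_{s=0}F(e^{sH})=\int\big(\operatorname{tr}H\Pi_u-t\operatorname{tr}H^T\Pi_v\big)\,d\mu=\operatorname{tr}\Big(H\int X\,d\mu\Big).$$
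Taking $H=\int X\,d\mu$ gives $\int X\,d\mu=0$.

### Step 3. The constant

By (1), (3) and Step 2,
$$\lambda_1\le24\pi\,\frac{1+3t^2}{1+t+t^2}\qquad\text{for every }t>0 .$$
Take $t=(\sqrt7-2)/3$, which satisfies $3t^2=1-4t$. The right side becomes
$$72\pi\,\frac{2-4t}{4-t}=16(4-\sqrt7)\pi .$$
This proves Theorem 1. ∎

## 3. A by-product: every genus

Step 2 needs no smallness condition on $t$. This lets us use all the derivatives of $u$ at once.

**Theorem 2.** *Let $g\ge2$, and let $c_1>\dots>c_g$ be real numbers with sum zero. Then*
$$\Lambda_1(g)\le4\pi(g-1)\,\frac{\sum_{k=1}^{g-1}k(k+1)(c_k-c_{k+1})^2}{\sum_{k=1}^g c_k^2}.$$

For $g=2$ the bound is $16\pi$. For $g=3$ the best choice of the $c_k$ gives Theorem 1.

*Proof.* Normalize the area to one. Write a basis of holomorphic 1-forms as a $\mathbb C^g$-valued form $u\,dz$. For $1\le k\le g$, put
$$w_k=u\wedge u'\wedge\dots\wedge u^{(k-1)} .$$
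A coordinate change multiplies $u^{(j)}$ by $(\varphi')^{j+1}$, modulo lower derivatives. So $w_k$ is a holomorphic $\frac{k(k+1)}2$-differential with values in $\bigwedge^k\mathbb C^g$. For independent linear forms $\ell_1,\dots,\ell_k$ we have
$$(\ell_1\wedge\dots\wedge\ell_k)(w_k)\not\equiv0,\tag{4}$$
because this is the Wronskian of the independent holomorphic functions $\ell_i(u)$.

Let $P_k$ be the orthogonal projection onto $V_k=\operatorname{span}(u,\dots,u^{(k-1)})$, and set $V_0=0$. The line $\mathbb Cw_k$ extends holomorphically over the zeros of $w_k$. It stays in the Grassmannian, which is a closed submanifold of projective space, so $P_k$ is smooth on $\Sigma$. Put $a_k=c_k-c_{k+1}>0$ and
$$X=c_gI+\sum_{k=1}^{g-1}a_kP_k .$$
The eigenvalues of $X$ are $c_1,\dots,c_g$. Hence $\operatorname{tr}X=0$ and $|X|^2=\sum c_k^2$.

*Energy.* Work away from the finitely many zeros of $w_g$. Let $e_1,\dots,e_g$ be the Gram–Schmidt orthonormalization of $u,\dots,u^{(g-1)}$, and let $r_j$ be the distance from $u^{(j-1)}$ to $V_{j-1}$. For $k<g$, let $M$ be the matrix with columns $u,\dots,u^{(k-1)}$. Then $P_k=M(M^*M)^{-1}M^*$, so
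$$(P_k)_z=(I-P_k)M'(M^*M)^{-1}M^*=\frac{r_{k+1}}{r_k}\,e_{k+1}e_k^* .$$
The last equality holds because both sides kill $V_{k-1}$ and $V_k^\perp$, and both send $u^{(k-1)}$ to $r_{k+1}e_{k+1}$. In particular, the matrices $(P_k)_z$ are mutually orthogonal.

Next, $|w_k|=r_1\cdots r_k$. The component of $w_k'=u\wedge\dots\wedge u^{(k-2)}\wedge u^{(k)}$ orthogonal to $w_k$ has length $r_1\cdots r_{k-1}r_{k+1}$. So (2) gives $|(\Pi_{w_k})_z|=r_{k+1}/r_k=|(P_k)_z|$. By the Lemma,
$$E(X)=\sum_{k<g}a_k^2\,E(\Pi_{w_k})\le4\pi(g-1)\sum_{k<g}k(k+1)a_k^2 .$$

*Mean zero.* For $A\in SL_g(\mathbb C)$, write $A_{[k]}=\bigwedge^kA$ and put
$$F(A)=\sum_{k<g}a_k\int\log\frac{|A_{[k]}w_k|}{|w_k|}\,d\mu .$$
Each integral tends to infinity with $|A|$. The bounded convergence argument of Step 2 applies, because of the following three facts.

1. The norm $C=|A_{[k]}|\ge1$ tends to infinity with $|A|$. To see this, let $\sigma_1\ge\dots\ge\sigma_g$ be the singular values of $A$. Then $\sigma_1\cdots\sigma_k\le C$, so $\sigma_{k+1}\cdots\sigma_g\ge1/C$. Hence $\sigma_{k+1}\ge1/C$, and therefore $\sigma_1\le C^k$.
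2. The matrix $A_{[k]}$ has determinant one and size $N=\binom gk$. So the quotients $\log(|A_{[k]}w_k|/|w_k|)/\log C$ lie in $[1-N,1]$.
3. The rows of $A_{[k]}$ are decomposable, that is, wedge products of $k$ linear forms. This is a closed condition, so any limit $L$ of the matrices $A_{[k]}/C$ has a nonzero decomposable row. By (4), $Lw_k$ has only finitely many zeros.

Thus $F$ attains its minimum. After a change of basis, it does so at $I$. For traceless Hermitian $H$,
$$0=\frac d{ds}\Big|_{s=0}F(e^{sH})=\sum_{k<g}a_k\int\sum_{j\le k}e_j^*He_j\,d\mu=\operatorname{tr}\Big(H\int X\,d\mu\Big).$$
Hence $\int X\,d\mu=0$, and (1) finishes the proof. ∎

**Corollary 3.** $\displaystyle\lim_{g\to\infty}\Lambda_1(g)/g=\pi$.

*Proof.* Let $h=\sum_{k\le g}1/k$, and take $c_k=k^{-1/2}-\frac1g\sum_{j\le g}j^{-1/2}$. Since $\sum_{j\le g}j^{-1/2}\le2\sqrt g$, we have $\sum c_k^2\ge h-4$. Also
$$k(k+1)(c_k-c_{k+1})^2=(\sqrt{k+1}-\sqrt k)^2\le\frac1{4k}.$$
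Once $h>4$, Theorem 2 gives
$$\Lambda_1(g)\le\pi(g-1)\,\frac{h}{h-4}.$$
Since $h\to\infty$, we get $\limsup\Lambda_1(g)/g\le\pi$.

The matching lower bound is known. For every $\varepsilon>0$ and every sufficiently large $g$, there is a closed hyperbolic surface of genus $g$ with $\lambda_1\ge\frac14-\varepsilon$. This follows from the theorem of Anantharaman and Monk [AM], and was first proved along a sequence of genera by Hide and Magee [HM]. Such a surface has area $4\pi(g-1)$, so $\liminf\Lambda_1(g)/g\ge\pi$. ∎

Thus hyperbolic metrics are asymptotically optimal among all Riemannian metrics.
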